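# Approximating (Unweighted) Tree Augmentation via Lift-and-Project: A Ratio Below 5/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cheriyan and Gao proved that a constant-level Lasserre tightening of an LP relaxation of the unweighted Tree Augmentation Problem (TAP) has integrality ratio at most $\frac32+\epsilon$. We lower the bound to $1.247$, for the same LP at a larger constant level and for all instances, with or without stems. The proof gives a deterministic polynomial-time algorithm whose guarantee is $1.247$ relative to this relaxation. The best published approximation guarantee for TAP is $1.393$, and a recent preprint announces $\frac43$. Our algorithm is a local search whose potential function is read off from a lifted solution and is gradually deformed into the true objective.

## 1. Introduction

An instance of TAP consists of a tree $T$ and a set $E$ of additional edges on its nodes, called *links*. A link *covers* the tree-edges on the path between its ends. We seek a smallest set of links covering every tree-edge; equivalently, adding these links makes $T$ 2-edge-connected.

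Frederickson and JáJá [10] gave a 2-approximation, even with link costs, and TAP is APX-hard [16]. Combinatorial algorithms reduced the guarantee to $1.875+\epsilon$ [18], $1.8$ [7] and $1.5$ [17]. Cheriyan and Gao obtained $\frac32+\epsilon$ relative to a Lasserre relaxation, first for stemless instances [4] and then in general [5].

Adjiashvili [1] introduced a decomposition into simpler instances. It led to the guarantees $\frac32+\epsilon$ of Fiorini et al. [9], $1.458$ of Grandoni, Kalaitzis and Zenklusen [11], and $1.393$ of Cecchetto, Traub and Zenklusen [2]. The last authors also obtained $1.29$ when every link joins two leaves [3]. A preprint of Kortsarz [15] announces $\frac43$ for TAP, without a bound on an integrality ratio. For the weighted problem, see [20, 6].

**Our results and techniques.** We prove that a constant level of the Lasserre tightening used in [4] has integrality ratio at most $1.247$, and we give a polynomial-time algorithm with this guarantee (Theorem 6.1). This improves on all the bounds above for unweighted TAP, including the leaf-to-leaf bound.

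We first reduce to instances in which every branch at the root has a small cover. This step adapts [1, 11]. On such instances, the decomposition theorem of Karlin, Mathieu and Nguyen [14] gives consistent distributions over the solutions for any few branches.

We then run a local search. Three earlier ideas inform it. Traub and Zenklusen [20] split links into vertical halves and used a non-oblivious potential. Hurkens and Schrijver [13] analysed large connected exchanges for set packing. Feldman [8] used a time-dependent objective in submodular maximization.

The new ingredients are the following.

- An exchange lemma (Lemma 5.1) divides the halves of two solutions into groups that can be swapped independently. It bounds the number of links leaving a group by credits attached to nodes.
- The potential function is the *expected* credit against the lifted solution. Averaging over two independent samples then bounds the loss by quadratic functions of the marginals.
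- Small acyclic families of groups lack credit. We handle them by moving the potential toward the true objective, and by changing the credit scheme along the way.

Section 2 fixes notation. Sections 3 and 4 present the relaxation and the reduction. Section 5 defines the potential function, Section 6 the algorithm, and Section 7 has the analysis.

## 2. Preliminaries and notation

**Links and halves.** Root $T$ at a node $r$. A *leaf* is a node without children, and $T_w$ is the subtree at $w$. For a set $A$ of tree-edges, $\operatorname{cov}(A)$ is the set of links covering an edge of $A$. As usual, we assume that the instance is feasible and *shadow-closed*: the ends of every subpath of a link's path are joined by a link. This does not change the optimum.

The *apex* of a link is the lowest common ancestor of its ends. It splits the link's path into one or two nontrivial vertical paths, the *halves* of the link. A half *starts* at its lower end, and its upper end is its *top*. A link with one half is an *up-link*. Every half is itself the path of an up-link.

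The incidence matrix of tree-edges and up-links is totally unimodular, which gives the following standard fact.

**Fact 2.1.** *Let $x\ge0$ fractionally cover a set $A$ of tree-edges. In polynomial time we can cover $A$ by at most $2x(\operatorname{cov}(A))$ up-links. If $x$ is supported on up-links, then at most $x(\operatorname{cov}(A))$ links of its support suffice.*

**Branches and covers.** A *branch* is a component of $T-r$ together with its edge to $r$. A link is *local* if its apex is not $r$. A local link is a *pair* if it has two halves and a *single* if it has one. Halves of local links are *local halves*.

A half with top $r$ is a *stub*. A link with apex $r$ is either a *cross link*, consisting of two stubs in different branches, or an *exposed stub*.

A *cover* $X$ is a multiset of links covering $T$. It is *simple* if no two of its halves start at the same node. Let $d(X)$ be its number of exposed stubs, and let $c(X)$ be its number of local links plus half its number of stubs. Then

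$$|X|=c(X)+\tfrac12d(X),\qquad 2c(X)=\#\text{halves}+\#\text{singles}.\tag{1}$$

An instance is *$K$-wide* if each branch can be covered by at most $K$ up-links. In particular, each branch then has at most $K$ leaves.

**Views and local distributions.** A *view* of a branch is a multiset of links that covers the branch and in which every link has a half in the branch. Views of two branches are *compatible* if they contain the same cross links between these branches.

A *$t$-local distribution* $\mu$ assigns to each set of at most $t$ branches a distribution on pairwise compatible views of them, consistently under taking marginals. Its *cost* is the sum over branches of the expected size of the view, with cross links counted as $\frac12$.

A *query* of depth $t$ is a decision tree that inspects at most $t$ views. Each outcome receives the probability that $\mu$ gives to the views inspected. By consistency, these probabilities sum to one and are unaffected by inspecting further views. Two queries of total depth at most $t$ can therefore be run on one probability space. If they always agree there, their answers have the same distribution.

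We write $X^*$ for a "random cover" drawn from $\mu$. Every expectation involving $X^*$ will be a sum of terms, each evaluated by a query of bounded depth.

**Normal covers.** On a $K$-wide instance, a cover or a view is *normal* if:

- **(N1)** the lowest edge of each half is covered by no other half;
- **(N2)** if a single starts at $v$, then no up-link starting at $v$ has a higher top;
- **(N3)** each branch has at most $K$ local links.

By (N1), a normal cover is simple and has at most $K$ stubs in each branch. So there are polynomially many normal views. A local distribution is *normal* if all its views are.

**Lemma 2.2.** *Let $0\le\eta\le1$. A cover $X$ of a $K$-wide instance can be made normal without increasing $|X|-\eta d(X)$, so that each new view is computed by a query of depth $K+1$. The same holds in expectation for local distributions, with $t$ divided by a constant depending on $K$.*

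*Proof.* Treat each branch separately. If it has more than $K$ local links, replace all its halves by a fixed cover with at most $K$ up-links. Then repeat two operations:

- if the lowest edge of a half is covered by another half, remove that edge from the half;
- if a single violates (N2), raise its top.

A half that becomes empty is deleted. The process ends because starts and tops only move upward.

Each link becomes the link formed by its surviving halves, if it has any. An exposed stub remains exposed or disappears. The initial replacement removes more links than it adds. Hence $|X|-\eta d(X)$ does not increase.

A new view depends only on the old view and on the views of the partners of its at most $K$ surviving stubs. The fate of each link depends on at most two views, so the accounting also holds in expectation. ∎

## 3. The initial LP

Two links *overlap* if they cover a common tree-edge and an end of one lies on the path of the other. The relaxation of [4] is

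$$
\begin{aligned}
(LP_0)\qquad \min\ x(E)\quad\text{subject to}\quad & x(\operatorname{cov}(e))\ge1 &&\text{for every tree-edge } e,\\
&x_\ell+x_{\ell'}\le1 &&\text{for all distinct overlapping }\ell,\ell',\\
&0\le x\le1.
\end{aligned}
$$

Its best integral solution has the optimal value of TAP [4, Proposition 3.1].

## 4. Lasserre tightening and its properties

The level-$t$ tightening $\mathrm{Las}_t(LP_0)$ consists of the vectors $(y_I)_{I\subseteq E,\,|I|\le2t+2}$ with $y_\emptyset=1$ whose moment matrix of order $t+1$ and slack moment matrices of order $t$ are positive semidefinite; see [4, Section 4]. We write $y_\ell$ for $y_{\{\ell\}}$. For $t\ge2$, every leaf edge $e$ satisfies $y(\operatorname{cov}(e))=1$ [4, Lemma 4.3].

**Theorem 4.1** ([14]; see [19, Theorem 2]). *Let $S\subseteq E$, and suppose that every feasible solution of $(LP_0)$ has at most $k<t$ ones in $S$. Then every $y\in\mathrm{Las}_t(LP_0)$, restricted to the coordinates of level $t-k$, is a convex combination of vectors $z\in\mathrm{Las}_{t-k}(LP_0)$ that are integral on $S$. Each such $z$ satisfies $z_I=\prod_{\ell\in I}z_\ell$ for $I\subseteq S$ with $|I|\le t-k$.*

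For $t>2k$, the theorem gives a random set $Z\subseteq S$ with $|Z|\le k$ and $\Pr[I\subseteq Z]=y_I$ for all $I\subseteq S$ with $|I|\le k$. These probabilities determine the distribution of $Z$ by inclusion–exclusion. Hence the distributions obtained for different sets $S$ agree on their intersections.

The next lemma is a version of the reduction in [1, 11] that preserves Lasserre solutions.

**Lemma 4.2.** *Let $\zeta\ge4$ be an integer. Let $x$ be a fractional cover with $x(\operatorname{cov}(e))=1$ for every leaf edge $e$. In polynomial time we can find a link set $F_0$, and a partition of the tree-edges not covered by $F_0$ into sets $A_j$, with the following properties. Here $\mathcal I_j$ is the instance obtained by contracting all tree-edges outside $A_j$.*

*(a) $|F_0|\le3x(E)/\zeta$ and $\sum_jx(\operatorname{cov}(A_j))\le(1+2/\zeta)\,x(E)$.*

*(b) Each $\mathcal I_j$ is $4\zeta^2$-wide.*

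*(c) For every $t'$ there is $t=t(\zeta,t')$ such that every $y\in\mathrm{Las}_t(LP_0)$ yields a normal $t'$-local distribution on $\mathcal I_j$ of cost at most $y(\operatorname{cov}(A_j))$.*

*Proof.* By Fact 2.1, at most $2x(E)/\zeta$ links cover all edges $e$ with $x(\operatorname{cov}(e))\ge\zeta$. Put these links in $F_0$ and contract those edges. No leaf edge is contracted in this step.

In the resulting tree, define the *load* of $v$ as the $x$-value of the links covering an edge below $v$, plus the number of marked proper descendants of $v$. Initially no node is marked. While some non-root node has load at least $\zeta^2$, choose a deepest one, cut off the edges below it as a *piece*, and mark it. The remaining edges form the last piece.

Suppose that $a$ nodes are marked. A link meeting a piece and also a later piece covers the edge above the first piece. So the $x$-values of the links meeting the pieces sum to at most $x(E)+a\zeta$. Each marked node counts toward at most one piece. Hence $a\zeta^2\le x(E)+a\zeta+a$, which gives $a\le2x(E)/\zeta^2$.

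For each marked node, add to $F_0$ an up-link that covers the edge above it and has the highest possible top. Let $A_j$ consist of the edges of piece $j$ not covered by $F_0$. This proves (a).

Let $B$ be a branch of a piece, at the root of that piece. It has at most $\zeta^2$ marked nodes, and $x(\operatorname{cov}(B))\le2\zeta^2$. Every branch of $\mathcal I_j$ lies in one such $B$. Thus Fact 2.1 gives (b).

For (c), let $V_B$ be the set of nodes of $T$ lying in unmarked nodes of $B$ other than the root of the piece. If nonempty, $V_B$ is a subtree of $T$. By the choice of the last links in $F_0$, every half covering an edge of $B\cap A_j$ starts in $V_B$.

The subtree $V_B$ has at most $5\zeta^2$ leaves. At most $4\zeta^2$ of them are leaves of $T$, since a link covers at most two leaf edges. Each of the others is the parent of a marked node.

Call a node of $V_B$ a *junction* unless it has exactly one child in $T$ and this child lies in $V_B$. Let $D_B$ consist of the edge above $V_B$ and all edges from a junction to a child in $V_B$. Then $|D_B|\le12\zeta^2$. Let $S_B$ be the set of links having a half that starts in $V_B$ and covers an edge of $D_B$. Any other link with a half starting in $V_B$ has a non-junction of $V_B$ as its apex, so it is an up-link inside $V_B$.

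Two links overlap if their halves cover the same edge and start on the same vertical path. Therefore a feasible solution of $(LP_0)$ has at most $|D_B|\cdot5\zeta^2\le60\zeta^4$ ones in $S_B$.

Apply Theorem 4.1 to unions of boundedly many sets $S_B$. This gives consistent distributions of the sets $Z\cap S_B$. Complete $Z\cap S_B$ to a cover of $B\cap A_j$ by a minimum number of the remaining up-links inside $V_B$, using a fixed rule. By Fact 2.1, applied to each vector $z$ in the decomposition, the expected size of the completion is at most the $y$-value of those remaining up-links that lie in $\operatorname{cov}(A_j)$.

The images of the chosen links define views on $\mathcal I_j$. A link whose image is a cross link has two halves, so it belongs to the sets $S_B$ on both sides. The views are therefore compatible, and their cost is at most $y(\operatorname{cov}(A_j))$. Lemma 2.2 with $\eta=0$ makes them normal. ∎

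## 5. Potential function for wide instances

Throughout this section the instance is $K$-wide.

### 5.1. Groups

Fix a branch, a simple cover $X$, and a normal view $X^*$. Colour the halves of $X$ in this branch *red* and those of $X^*$ *blue*. A red and a blue half are distinct objects even if they are the same path.

A non-leaf node $w$ is *sealed* if a blue half starts at $w$ and no blue single has apex $w$. By (N1), a sealed node is the apex of a blue pair. In particular, it has at least two children.

For a set $G$ of halves, let

- $\delta(G)$ be its number of stubs;
- $b(G)$ be the number of nodes at which one of its local halves starts;
- $s(G)$ be its number of blue singles;
- $R(G)$ be its number of red pairs with sealed apex.

**Lemma 5.1.** *In polynomial time, the halves in the branch can be partitioned into groups with the following properties.*

1. *Halves starting at the same node are in the same group, and so are the two halves of a pair.*
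2. *Each tree-edge is covered by a red half and a blue half of the same group.*
3. *A red stub and a blue stub with the same start form a group by themselves, called an* idle *group.*
4. *Every group $G$ satisfies $b(G)-s(G)-2R(G)\ge2\max\{\delta(G)-2,\,0\}$.*

*Proof.* Process the non-root nodes of the branch, children before parents, breaking all ties by a fixed rule. A half is *open* from the time its start is processed until its link is closed. Stubs are never closed. At a node $w$, do the following.

(i) Close the local links with apex $w$ in this order: blue pairs, red pairs, red singles, blue singles. On closing a pair, unite the groups of its halves.

(ii) If any halves start at $w$, put them in a new group.

(iii) The open halves starting in $T_w$ are now exactly those covering the edge above $w$, and both colours occur among them. If none of their groups has open halves of both colours, unite one group that has an open red half with one that has an open blue half.

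Properties 1–3 are immediate. For property 4, let $o$ be the number of open halves of a current group, and put

$$\psi=b-s-2R-2(o-2),$$

where $s$ and $R$ count only links already closed. Let $\alpha$ and $\alpha^*$ be the numbers of its open red and blue halves, *with each stub counted twice*. Put $g(k)=\max\{2-k,0\}$. Call a group *bare* if it consists of just two open local halves with the same start. We maintain

$$\psi\ \ge\ g(\alpha)+g(\alpha^*)-[\text{the group is bare}].\tag{2}$$

*A new group.* The five possibilities all give equality:

| Halves in the group | two local | local and stub | two stubs | one local | one stub |
|---|---|---|---|---|---|
| $\psi$ | 1 | 1 | 0 | 3 | 2 |

*A union in (iii).* One group has $\alpha^*=0$ and the other has $\alpha=0$. So the right side of (2), summed over the two groups, drops by $4$. The sum of the values of $\psi$ also drops by $4$.

*A pair joining two groups.* Suppose the pair is red; the blue case is symmetric. Apart from a change in $R$, the values of $\psi$ add. We have

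$$g(\alpha_1+\alpha_2-2)\le g(\alpha_1)+g(\alpha_2)\qquad(\alpha_1,\alpha_2\ge1),$$

$$g(\alpha_1^*+\alpha_2^*)\le g(\alpha_1^*)+g(\alpha_2^*)-[\alpha_1^*=1]-[\alpha_2^*=1].$$

A bare group has $\alpha^*=1$, so these inequalities preserve (2).

If the pair is red and $w$ is sealed, then $\psi$ loses another $2$. In this case every blue half starting strictly below $w$ has already been closed. Hence $\alpha_1^*=\alpha_2^*=0$, and the second inequality has slack $2$.

*A pair inside one group.* The group is not bare. The value $\psi$ rises by at least $4-2=2$, and the right side of (2) rises by at most $2$.

*A red single.* The value $\psi$ rises by $2$, and the right side rises by at most $2$.

*A blue single.* The value $\psi$ rises by $1$. By (N2), a red half with the same start has its top at or below $w$, so it is already closed. Thus the group is not bare, and the right side rises by at most $1$.

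At the end $o=\delta$ and no group is bare. By (2), $\psi\ge0$ always, $\psi\ge2$ if $\delta=1$, and $\psi\ge4$ if $\delta=0$. This is property 4. ∎

### 5.2. Credit assignment

We need three more counts for a group $G$:

- $a(G)$ is its number of stubs at whose start there is no stub of the other colour;
- $f(G)$ is the number of nodes at which a blue half of $G$ starts but no red half does;
- $\nu(G)$ is its number of blue local halves starting at non-leaves.

For $0<\tau\le1$ put $u=(1-\tau)/\tau$. The *credit* of a group at time $\tau$ is

$$
\mathrm{cr}_\tau=
\begin{cases}
2a & \text{if }\tau<\frac35,\\[2pt]
b-s-2R+u\left(3f+\frac72s+R+\frac12\nu\right)&\text{if }\tau\ge\frac35.
\end{cases}
$$

A non-idle group has $a=\delta$, and an idle group has $\delta=2$. Together with Lemma 5.1, this shows that every group satisfies

$$\mathrm{cr}_\tau\ge2\max\{\delta-2,\,0\}.\tag{3}$$

Write $\mathrm{cr}_\tau(X,X^*)$ for the total credit over all branches.

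### 5.3. Weights

Fix a normal local distribution $\mu$. For a node $v\ne r$, define:

- $p_v$, the probability that a stub of $X^*$ starts at $v$;
- $q_v$, the probability that a local half of $X^*$ starts at $v$;
- $\pi_v=p_v+q_v$, which equals $1$ at a leaf;
- $z_v$, the probability that $v$ is sealed;
- $\sigma_v$, the expected number of singles of $X^*$ with apex $v$.

At a non-leaf, $z_v\le\pi_v\le z_v+\sigma_v$.

Let $h=1/J$, where $J$ is a large multiple of $5$. A tilde denotes rounding down to a multiple of $h$. Put $\gamma_v=\min\{\tilde p_v,\frac12\}$ at a leaf and $\gamma_v=1-\tilde q_v$ elsewhere.

The weight $\omega_\tau(X)$ is the sum of the following contributions.

- For $\tau<\frac35$, each stub starting at $v$ contributes $2(1-2\tilde p_v)$.
- For $\tau\ge\frac35$:
  - each local half starting at $v$ contributes $\gamma_v$;
  - each half starting at a non-leaf $v$ contributes, in addition, $-3u\tilde\pi_v$;
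  - each pair with apex $w$ contributes $-(2-u)\min\{\tilde z_w,\frac12\}$.

With $\tau_j=jh$, our potential function at step $j$ is

$$\Phi_j(X)=c(X)+\frac{\tau_j}2d(X)+W_j(X),\qquad W_j(X)=\frac h4\sum_{i=j}^{J-1}\omega_{\tau_i}(X).$$

Note that $\Phi_J(X)=|X|$.

**Lemma 5.2.** *There are numbers $\beta_\tau$ such that every simple cover $X$ satisfies*

$$\mathbb E\,\mathrm{cr}_\tau(X,X^*)\le\omega_\tau(X)+\beta_\tau,$$

*and such that $B_\tau=\beta_\tau+\mathbb E\,\omega_\tau(X^*)$ satisfies*

$$\frac h4\sum_{j=1}^{J-1}\tau_jB_{\tau_j}\le\bigl(0.2465+O(h)\bigr)\,\mathbb E\,c(X^*).$$

*Proof.* For $\tau<\frac35$, the expected contribution of $v$ to $a$ is $p_v+(1-2p_v)[X\text{ has a stub starting at }v]$. So $\beta_\tau=2\sum_vp_v$ works.

Let $\tau\ge\frac35$. The expected contribution of $v$ to $b$ is $1$ if a local half of $X$ starts at $v$, and $q_v$ otherwise. At a leaf, $q_v\le1-\gamma_v$. The expected contribution of $v$ to $f$ is $\pi_v$ if no half of $X$ starts at $v$, and $0$ otherwise. A red pair with apex $w$ contributes $z_w$ to $\mathbb ER$. So we may take

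$$\beta_\tau=\sum_{v\text{ leaf}}(1-\gamma_v)+\sum_{v\ne r\text{ non-leaf}}\Bigl(q_v+3u\pi_v+\tfrac u2q_v-\bigl(1-\tfrac72u\bigr)\sigma_v\Bigr).$$

For the second claim, we may ignore the rounding and replace the sum by $\frac18\int_0^12\tau B_\tau\,d\tau$. Both changes cost $O(h)\,\mathbb Ec(X^*)$. The relevant integrals are

$$\int_0^{3/5}2\tau\,d\tau=0.36,\qquad\int_{3/5}^12\tau\,d\tau=0.64,\qquad\int_{3/5}^12\tau u\,d\tau=0.16.$$

We bound the contribution of each node to $\int_0^12\tau B_\tau\,d\tau$, dropping subscripts.

A leaf contributes

$$1.44\,p(1-p)+0.64\bigl(1-p\min\{p,\tfrac12\}\bigr)\le0.8893.$$

Indeed, for $p\le\frac12$ the left side is $0.64+1.44p-2.08p^2$, and for $p\ge\frac12$ it is decreasing.

At a non-leaf, the expected number of blue pairs with that apex is at least $z$. So its contribution is at most

$$\Theta=1.92p+1.84q-1.44p^2-0.64q^2-0.48\pi^2-1.12\,z\min\{z,\tfrac12\}-0.08\sigma.$$

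If the node has one child, then $z=0$ and $\pi\le\sigma$. Hence $\Theta\le1.92\pi\le0.986(\pi+\sigma)$.

If it has at least two children, use

$$1.44p^2\ge0.244p-0.0104,\qquad0.64q^2\ge0.164q-0.0106,$$

together with $z\le\pi\le z+\sigma$. These give

$$\Theta\le0.986\pi+0.69\sigma+0.021+\bigl(0.69z-0.48z^2-1.12\,z\min\{z,\tfrac12\}\bigr).$$

The bracket is at most $0.69^2/6.4<0.0744$ for $z\le\frac12$, and it is negative for $z\ge\frac12$. Thus $\Theta\le0.986(\pi+\sigma)+0.0954$.

There are fewer nodes with at least two children than leaves, and $0.8893+0.0954<0.986$. By (1), the integral is therefore at most

$$0.986\sum_v(\pi_v+\sigma_v)=2\cdot0.986\;\mathbb Ec(X^*).$$

Dividing by $8$ completes the proof. ∎

## 6. Algorithm

Our main result is the following.

**Theorem 6.1.** *There is an absolute constant $t$ such that $\mathrm{Las}_t(LP_0)$ has integrality ratio at most $1.247$ for TAP. Moreover, a deterministic polynomial-time algorithm finds a cover of size at most $1.247\,y(E)$, where $y$ is an optimal solution of $\mathrm{Las}_t(LP_0)$.*

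We derive it from a result on wide instances, which is proved in Section 7.

**Theorem 6.2.** *For every $K$ there are $t'$ and a polynomial-time algorithm that, on a $K$-wide instance, finds a cover of size at most $1.2466\,\Lambda$. Here $\Lambda$ is the minimum cost of a normal $t'$-local distribution.*

*Proof of Theorem 6.1.* We use the ellipsoid method in the round-or-cut manner of [11, 2]. Put $\zeta=10^5$, $K=4\zeta^2$ and $\rho=1.2466$. Take $t'$ from Theorem 6.2 and $t\ge2$ from Lemma 4.2(c).

For a guess $\theta$, search over $x\in[0,1]^E$ subject to the covering constraints, the equalities at leaf edges, and $x(E)\le\theta$. Given such an $x$, apply Lemma 4.2, and use Theorem 6.2 to cover each $\mathcal I_j$ by a set $F_j$. Every $y\in\mathrm{Las}_t(LP_0)$ satisfies

$$y(\operatorname{cov}(A_j))\ge|F_j|/\rho.$$

If $x$ violates one of these inequalities, return it as a cutting plane. Otherwise $F_0\cup\bigcup_jF_j$ gives a cover of size at most $\bigl(3/\zeta+\rho(1+2/\zeta)\bigr)\theta$.

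The cuts have polynomial encoding length. So in polynomial time the method either produces a cover or shows that the inequalities generated are infeasible [12]. The latter is impossible when $\theta\ge y(E)$.

Try all multiples of $1/\zeta$ up to $|E|$, and keep the best cover. One successful guess is at most $(1+1/\zeta)y(E)$, which gives the bound $1.247\,y(E)$. ∎

### 6.1. Switches

Let $X$ be a simple cover. Choose compatible normal views for some branches, form their groups by Lemma 5.1, and choose a set $C$ of these groups.

To *switch* $C$, delete its red halves and insert its blue halves. Blue pairs in $C$, and blue cross links with both stubs in $C$, are inserted as links. A cross link of either colour with exactly one stub in $C$ leaves one exposed stub. By Lemma 5.1(1) and (2), the result is a simple cover.

To *tidy* a cover, repeatedly delete a stub that starts at a proper ancestor of the start of another stub. This preserves feasibility and leaves at most $K$ stubs in each branch.

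Tidying does not increase $\Phi_j$. A stub has weight at least $-2$ at all times, since $u\le\frac23$ for $\tau\ge\frac35$. So deleting it changes $\Phi_j$ by at most $-\frac12+\frac{\tau_j}2+\frac{1-\tau_j}2=0$.

### 6.2. Algorithm in summary

Choose $h$ sufficiently small, and then $\eta>0$ sufficiently small in terms of $K$. Put $N=\lceil2K/\eta^2\rceil$ and $N'=(2K+1)^N$. Let $Q=Q(K,N)$ bound the depth of the queries used in Section 7.2. Put $t_i=(2Q)^{i+1}$ for $0\le i\le\lceil\eta^{-2}\rceil$, and let $t'$ be the largest $t_i$.

> **Algorithm 1.**
>
> 1. For each $i$, compute the minimum $\lambda_i$ of $\mathbb E\bigl[|X^*|-\eta d(X^*)\bigr]$ over normal $t_i$-local distributions.
> 2. Choose $i\ge1$ minimizing $\lambda_i-\lambda_{i-1}$. Let $\mu$ attain $\lambda_i$, and define the potentials from $\mu$.
> 3. Let $X$ be any normal cover.
> 4. For $j=1,\dots,J-1$: while a switch of at most $N'$ groups decreases $\Phi_j$, perform it and tidy the result. Call the final cover $X_j$.
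> 5. Return $X_{J-1}$.

Step 1 solves a constant number of LPs of polynomial size. Since $0\le\lambda_0\le\lambda_1\le\dots\le\Lambda$, the choice in Step 2 gives

$$\lambda_i-\lambda_{i-1}\le\eta^2\Lambda,\qquad\mathbb E|X^*|\le\Lambda/(1-\eta).\tag{4}$$

There are polynomially many switches to test. The values of $\Phi_j$ are multiples of a positive constant depending only on $h$, and their absolute value is $O(|V(T)|)$. Hence the algorithm runs in polynomial time.

## 7. Analysis of the algorithm

Fix $j$, and write $X=X_j$, $\tau=\tau_j$ and $\mathrm{cr}=\mathrm{cr}_\tau$. Compare $X$ with $X^*$ drawn from $\mu$.

Let $H$ be the multigraph whose vertices are the groups and whose edges are the red and blue cross links. A branch contains at most $2K$ stubs of the two colours together. Thus $H$ has maximum degree at most $2K$, and each branch has at most $2K$ non-isolated groups.

For a set $C$ of groups, let $c,d,W$ be the contributions of its red halves to $c(X),d(X),W_j(X)$. Let $c^*,d^*,W^*$ be the corresponding blue contributions. All counts of Section 5 are summed over $C$. Define

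$$
\begin{aligned}
\operatorname{gain}(C)&=c-c^*+\tfrac\tau2(d-d^*)+W-W^*,\\
\operatorname{excess}(C)&=c-c^*+\tau(d-d^*)+W-W^*-\tfrac\tau4\,\mathrm{cr},\\
\operatorname{slack}(C)&=\mathrm{cr}-2\sum_{G\in C}(\delta(G)-2).
\end{aligned}
$$

By (3), the slack is nonnegative. We will show that the expected total excess is negligible.

### 7.1. Small components have enough credit

**Lemma 7.1.** *If $|C|\le N'$ and $C$ spans $e(C)$ edges of $H$, then*

$$\operatorname{excess}(C)\le\tau\bigl(|C|-e(C)-d^*\bigr)-\tfrac\tau4\operatorname{slack}(C).$$

*In particular, $\operatorname{excess}(C)\le1$ if $C$ is connected.*

*Proof.* Let $e_{\rm out}$ edges leave $C$. Each creates one exposed stub when $C$ is switched. Local optimality therefore gives $\operatorname{gain}(C)\le\frac\tau2e_{\rm out}$. Now substitute $e_{\rm out}=\sum_{G\in C}\delta(G)-2e(C)-d-d^*$. ∎

A component of $H$ is *small* if it has fewer than $N$ groups. For a component, let

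$$\Delta=c+\tfrac12d-c^*-\tfrac12d^*.$$

This is its number of red links minus its number of blue links, so it is an integer. Call a small component *neutral* if $d^*=0$, $d\ge1$ and $\Delta\le0$.

**Lemma 7.2.** *A small component $C$ that is not neutral has $\operatorname{excess}(C)\le0$.*

*Proof.* By Lemma 7.1, we may assume that $C$ is a tree and $d^*=0$. It then suffices to prove $\operatorname{slack}(C)\ge4$. In this situation

$$\sum_{G\in C}(\delta(G)-2)=d-2,\qquad\operatorname{gain}(C)\le0.$$

If $d=0$, the claim follows from $\mathrm{cr}\ge0$. Otherwise $\Delta\ge1$, since $C$ is not neutral.

*Case 1: $\tau<\frac35$.* A non-idle group has slack $2\delta-2(\delta-2)=4$. If all groups were idle, we would have $c=c^*$, $W=W^*$ and $d=2$. This would give $\operatorname{gain}(C)=\tau>0$, a contradiction.

*Case 2: $\tau\ge\frac35$.* Let $k$ count the nodes at which a red half of $C$ starts but no blue half does. Put $m=2(c^*-c)$. By (1),

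$$m\le f-k+s,\qquad d=m+2\Delta.$$

By Lemma 5.1(4), the quantity $\psi=b-s-2R-2(d-2)$ is nonnegative. We can write

$$b=2m+4(\Delta-1)+\psi+s+2R.\tag{5}$$

Next we bound the blue weight of $C$ minus its red weight, at any time at least $\frac35$. Let $b'$ count the nodes of $C$ at which a blue local half starts but no red local half does.

- The terms $\gamma_v$ contribute at most $\frac12(b'+\nu)$, since $\gamma_v\le\frac12$ at leaves and $\gamma_v\le1$ elsewhere.
- The terms involving $\tilde\pi_v$ contribute at most $2k$.
- Each red pair contributes at most $1$, and blue pairs contribute at most $0$.

There are at most $(b-b')/2$ red pairs. So the difference is at most $\frac12(b+\nu)+2k$, and hence

$$W^*-W\le(1-\tau)\Bigl(\frac{b+\nu}8+\frac k2\Bigr).$$

We also have $\operatorname{gain}(C)=\tau\Delta-(1-\tau)\frac m2-(W^*-W)\le0$. Substituting (5) and using $\frac34m+\frac12k\le\frac34(f+s)$ gives

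$$\tau\Delta\le(1-\tau)\Bigl(\frac34(f+s)+\frac{\Delta-1}2+\frac{\psi+s+2R+\nu}8\Bigr).$$

Since $\Delta\ge1$ and $\tau\ge(1-\tau)/2$, this inequality remains true with $\Delta$ replaced by $1$. Multiplying it by $4/\tau$ yields

$$4\le u\Bigl(3f+\frac72s+R+\frac\nu2\Bigr)+\frac u2\psi\le u\Bigl(3f+\frac72s+R+\frac\nu2\Bigr)+\psi=\operatorname{slack}(C).\qquad∎$$

### 7.2. Neutral components and large components

**Lemma 7.3.** *The expected number of neutral components is at most $\eta\Lambda$.*

*Proof.* In $X^*$, replace the blue halves of every neutral component by its red halves. Lemma 5.1(1) and (2) are symmetric in the colours, so the result is a cover. No cross link leaves a component. Hence each replacement changes $|X^*|-\eta d(X^*)$ by $\Delta-\eta d\le-\eta$.

Now normalize by Lemma 2.2. Since $H$ has bounded degree and neutral components are small, each final view is computed by a query of bounded depth. We thus obtain a normal $t_{i-1}$-local distribution, whose objective value is at least $\lambda_{i-1}$.

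Whether a given component occurs is decided by a query from any branch it meets, and these queries agree. So the decreases add in expectation. The expected number of neutral components is therefore at most $(\lambda_i-\lambda_{i-1})/\eta$, and (4) finishes the proof. ∎

**Lemma 7.4.** *The expected total excess of all groups is at most $9K\eta\Lambda$.*

*Proof.* Let $n$ be the number of branches. Every view contains a stub, so $n\le2\Lambda$.

Select each branch independently with probability $\eta$. A group in a non-small component is a *centre* if its branch is selected. Partition all groups into *clusters* as follows.

- Each small component is a cluster.
- Any other group within distance $N$ of a centre joins its nearest centre, with ties broken by a fixed order of the centres.
- Each remaining group is a cluster by itself.

Every cluster is connected, because the groups on a shortest path from a group to its centre join that same centre. Every cluster has at most $N'$ groups.

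The expected number of centres is at most $2K\eta n$. In a non-small component, a ball of radius $N$ contains at least $N$ groups, and so meets at least $N/(2K)$ branches. It contains no centre with probability at most $(1-\eta)^{N/(2K)}\le\eta$. Hence the expected number of clusters outside small components is at most $4K\eta n\le8K\eta\Lambda$.

For a fixed selection of branches, a query of bounded depth from any branch finds all clusters meeting that branch. Thus each possible cluster $C$ has a well-defined probability, independent of the branch from which it is found. The expected total excess is $\sum_C\Pr[C]\operatorname{excess}(C)$.

By Lemmas 7.1 and 7.2, each cluster has excess at most $1$, and small non-neutral components have excess at most $0$. Lemma 7.3 now gives the bound. ∎

### 7.3. Proof of Theorem 6.2

Put $V_j=\Phi_j(X_j)$ for $1\le j<J$, and $V_J=\Phi_J(X_{J-1})=|X_{J-1}|$. Also put

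$$D_j=\tfrac12d(X_j)-\tfrac14\omega_{\tau_j}(X_j).$$

Lemma 7.4 and the first part of Lemma 5.2 give $V_j+\tau_jD_j\le U_j$, where

$$U_j=\mathbb E\bigl[c(X^*)+\tau_jd(X^*)+W_j(X^*)\bigr]+\frac{\tau_j}4\beta_{\tau_j}+9K\eta\Lambda.$$

Step $j+1$ starts from $X_j$ and never increases its potential. Therefore $V_{j+1}\le\Phi_{j+1}(X_j)=V_j+hD_j$. Combining the two inequalities,

$$\tau_jV_{j+1}\le\tau_jV_j+h(U_j-V_j)=\tau_{j-1}V_j+hU_j.$$

Since $\tau_0=0$, summing over $j=1,\dots,J-1$ gives $(1-h)V_J\le h\sum_jU_j$. Moreover,

$$h\sum_j\tau_j=\frac{1-h}2,\qquad h\sum_jW_j=\frac h4\sum_j\tau_j\,\omega_{\tau_j}.$$

Using (1), we obtain

$$(1-h)\,|X_{J-1}|\le(1-h)\,\mathbb E|X^*|+\frac h4\sum_j\tau_jB_{\tau_j}+9K\eta\Lambda.$$

The second part of Lemma 5.2 and (4) now show that

$$|X_{J-1}|\le\bigl(1.2465+O(h)+O(K\eta)\bigr)\Lambda.$$

For sufficiently small $h$ and $\eta$, this is at most $1.2466\,\Lambda$. This proves Theorem 6.2, and hence Theorem 6.1. ∎

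## 8. Conclusions

A constant level of the Lasserre tightening of $(LP_0)$ has integrality ratio below $\frac54$ on every instance of TAP, and the bound is algorithmic. The level and the exponent of the running time are very large, and we have not tried to reduce them.

We do not determine the optimal ratio, and we do not claim that $1.247$ is tight for the algorithm. APX-hardness rules out a polynomial-time guarantee of $1+\epsilon$ unless P = NP. Our two credit schemes have a limit of their own. Under any mixture of them, a leaf with $p_v=\frac13$ contributes $\frac89$ in the proof of Lemma 5.2. Thus this accounting cannot go below $\frac{11}9$, and passing that value calls for a stronger form of Lemma 5.1.
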